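\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tZ}{\widetilde{\mathbb Z}}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Exact one-arm asymptotics for the metric graph GFF]{Exact one-arm asymptotics for the metric graph Gaussian free field in dimensions six and higher}
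\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an asymptotic equivalent for the one-arm probability of the critical level-set of the Gaussian free field on the metric graph $\tZ^d$, for every $d\ge6$. The probability is asymptotic to a constant times $N^{-2}$ when $d>6$, and to an explicit constant times $N^{-2}\sqrt{\log N}$ when $d=6$. The constant depends on the shape of the box through the maximal solution of $\Delta W=W^2$. This sharpens the up-to-constants estimates of Cai and Ding ($d>6$) and of Gao ($d=6$). We also show that for all $d\ge 6$ the cluster conditioned on the one-arm event converges to the range of a super-Brownian excursion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the critical level-set of the Gaussian free field (GFF) on the metric graph $\tZ^d$, the union of the unit segments joining neighboring points of $\Z^d$. For $d\ge3$ and $x,y\in\Z^d$, let $G(x,y)$ be $(2d)^{-1}$ times the expected number of visits to $y$ by a simple random walk from $x$, and put $g=G(0,0)$. The GFF $\phi$ is obtained from the centered Gaussian field on $\Z^d$ with covariance $G$ by placing independent standard Brownian bridges on the edges. The other usual normalizations give the same level-set $\{\phi\ge0\}$.

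Lupu \cite{Lupu} showed that $0$ is the critical level and that $\{\phi\ge0\}$ does not percolate. For a bounded open set $\Omega\subset\mathbb R^d$ containing $0$, define the \emph{one-arm probability}
\[
\theta_\Omega(N):=\PP\big(0\text{ is connected to }\Z^d\setminus N\Omega\text{ in }\{\phi\ge0\}\big).
\]
The choice $\Omega=(-1,1)^d$ gives the probability $\theta(N)$ of reaching the boundary of the box $[-N,N]^d$. After the polynomial bounds of Ding and Wirth \cite{DW}, the order of $\theta(N)$ was determined in every dimension:
\begin{itemize}
\item for $d>6$, $\theta(N)\asymp N^{-2}$ (Cai and Ding \cite{CD1}; see Rodriguez, Shi and Zhang \cite{RSZ} for general graphs);
\item for $3\le d\le5$, $\theta(N)\asymp N^{1-d/2}$ (Cai and Ding \cite{CD2}, and Drewitz, Pr\'evost and Rodriguez \cite{DPR} for $d=3$);
\item for $d=6$, $\theta(N)\asymp N^{-2}\sqrt{\log N}$ (Gao \cite{Gao}; also announced in \cite{RSZ}).
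\end{itemize}
For $3\le d\le5$, Cai and Ding \cite{CD3} have constructed the scaling limit of the clusters and obtained exact asymptotics for the tail of their diameter. We obtain exact asymptotics in all the remaining dimensions. Let $W_\Omega$ be the maximal non-negative solution of $\Delta W=W^2$ in $\Omega$.

\begin{theorem}\label{thm1}
For each $d\ge6$ there is $\alpha_d\in(0,\infty)$ such that for every bounded convex open set $\Omega\ni0$, as $N\to\infty$,
\[
\theta_\Omega(N)\sim
\begin{cases}
\alpha_dW_\Omega(0)\,N^{-2},&d>6,\\[2pt]
\alpha_6W_\Omega(0)\,N^{-2}\sqrt{\log N},&d=6.
\end{cases}
\]
Moreover, $\alpha_6=(4\pi^2\sqrt g)^{-1}$.
\end{theorem}

\begin{remark}
For the Euclidean unit ball of $\mathbb R^6$ one has $W_\Omega(\xi)=24(1-|\xi|^2)^{-2}$, so that
\[
\theta_\Omega(N)\sim\frac{6}{\pi^2\sqrt g}\cdot\frac{\sqrt{\log N}}{N^2}.
\]
For $d>6$, the constant $\alpha_d$ is given by \eqref{alpha} and \eqref{kappa} in terms of the incipient infinite cluster. By Lupu's coupling, Theorem \ref{thm1} holds for critical loop soup clusters with $2\alpha_d$ in place of $\alpha_d$.
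\end{remark}

Werner \cite{W1} predicted that large clusters are super-Brownian for $d>6$, and Gao \cite{Gao} expects the same for $d=6$. Our second result confirms this for the cluster of the origin, viewed as a compact set. Let $\cK_N$ be $N^{-1}$ times the set of vertices connected to $0$ in $\{\phi\ge0\}$. Let $\mathbb N_0$ be the excursion measure of the Brownian snake started at $0$, and let $\cZ$ be its range.

\begin{theorem}\label{thm2}
Let $d\ge6$ and let $\Omega$ be as in Theorem \ref{thm1}. The law of $\cK_N$ given $\{\cK_N\not\subset\Omega\}$ converges weakly, for the Hausdorff distance, to the law of $\cZ$ under $\mathbb N_0(\,\cdot\mid\cZ\not\subset\Omega)$.
\end{theorem}

For high-dimensional Bernoulli percolation, super-Brownian limits and sharp one-arm asymptotics were recently established in the works of Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS}, Blanc-Renaudie and Hutchcroft \cite{BH}, and Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK}. These results rest on the asymptotics of $k$-point functions. Here the differential equation is derived directly, and no earlier one-arm estimate is used.

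Let us describe the argument. As in \cite{CD2,Gao}, we work with the weighted probability $u(x)$ that $x$ is connected to the boundary, the weight being $|\phi_x|$. Exploring the negative clusters attached to the boundary shows that $u$ fails to be harmonic only because Brownian motion may hit them. For $d\ge6$, averages of the field over the positive boundary clusters obey a law of large numbers. The negative clusters therefore act as a deterministic killing rate, much as small holes do in homogenization \cite{CM}. The main task is to show that this rate is asymptotically proportional to $u$.

For this we insert a Brownian path into the cluster by Dynkin's isomorphism. This description of conditioned clusters comes from Werner's switching identity \cite{W2}. Gao \cite{Gao} used it in dimension six to prove an up-to-constants upper bound on the capacity of the cluster. To get the exact constant we show that the Green potential of the cluster concentrates, an idea that goes back to Lawler's work on random walks in four dimensions \cite[Chapter 3]{Law}. The mean of the potential then satisfies a closed recursion over scales. Recursions of this kind also produce the logarithmic corrections in Hutchcroft's work on long-range percolation \cite{Hut}.

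We do not obtain a rate of convergence, and we do not treat the counting measure or the intrinsic metric of the cluster.

\section{Preliminaries}

From now on $d\ge6$.

\subsection{Sets and constants}
Points of $\Z^d$ are called vertices, and sums run over vertices unless stated otherwise. We write $|\cdot|$ for the Euclidean norm and $D(x,r):=\{y\in\Z^d:|y-x|<r\}$. For $D\subset\Z^d$, the set $\overline D$ consists of $D$ and its neighbors. Constants $c,C$ depend only on $d$ and on the parameters shown in brackets. Set
\[
\Lambda(r):=\begin{cases}1,&d>6,\\ \sqrt{\log(2+r)},&d=6,\end{cases}\qquad\omega(r):=\frac{\Lambda(r)}{(1+r)^2}.
\]
We will repeatedly use that $r^{1-d/2}=o(\omega(r))$ as $r\to\infty$.

\subsection{Brownian motion and Green's function}
Let $X$ be Brownian motion on $\tZ^d$, with law $P_x$, and let $\bP_x:=P_x\otimes\PP$. We extend $G$ to $\tZ^d$ as the covariance of $\phi$, and normalize the local times $\ell_t$ of $X$ by $E_x\ell_\infty(y)=G(x,y)$. Let $\cR[s,t]$ be the range of $X$ on $[s,t]$, and $\cR_t:=\cR[0,t]$. By the Ray--Knight theorem, for $t>0$ the set $\{\ell_t>0\}$ is connected, is dense in $\cR_t$, and contains every vertex visited before time $t$.

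When $X$ starts at a vertex, it reaches the successive positions $S_0,S_1,\dots$ of a simple random walk at times $0=\sigma_0<\sigma_1<\cdots$. For $D\subset\Z^d$, let $\tau_D$ be the hitting time of $\Z^d\setminus D$, and put
\[
G_D(x,y):=E_x\ell_{\tau_D}(y),\qquad \cH_Df(x):=E_xf(X_{\tau_D}).
\]
We write $G_Df(x)=\sum_yG_D(x,y)f(y)$, $\langle f,f'\rangle=\sum_yf(y)f'(y)$ and $\|f\|_G^2=\langle f,Gf\rangle$. For open $O\subset\tZ^d$, let $G^O$ be the Green's function killed outside $O$, and $\phi^O$ the corresponding GFF.

We use standard random walk estimates \cite{LL}, including Harnack's inequality and the gradient estimate for harmonic functions. In particular $G(0,y)=a_d|y|^{2-d}+O(|y|^{-d})$, and $G_2(y):=\sum_zG(0,z)G(z,y)\asymp(1+|y|)^{4-d}$. For $d=6$,
\begin{equation}\label{green6}
G(0,y)\sim\frac1{4\pi^3|y|^4},\qquad G_2(y)\sim\frac1{16\pi^3|y|^2}.
\end{equation}
The mean number of steps needed to leave $D=D(x,r)$ from $x$ is asymptotic to $r^2$, so $\sum_zG_D(x,z)\sim r^2/(2d)$.

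\subsection{Sign clusters}
A \emph{cluster} is a component of $\{\phi\ne0\}$. We write $K\lr K'$ if some cluster meets both $K$ and $K'$. We need the following known facts.
\begin{enumerate}
\item[(F1)] All clusters are bounded. Given $|\phi|$, their signs are independent and uniform. The same holds for $\phi^O$. Almost surely, vertices connected in $\{\phi\ge0\}$ lie in the same positive cluster. See \cite{Lupu} and \cite[Section 3.1]{CD1}.
\item[(F2)] The field $\phi^2/2$ is the occupation field of a Poisson process of loops, and the loops inside $O$ produce $(\phi^O)^2/2$ \cite{Lupu}. Hence $|\phi|$ satisfies the FKG inequality. Moreover, we can couple the fields so that $|\phi^O|\le|\phi|$, and so that the fields $|\phi^O|$ of disjoint sets $O$ are independent.
\item[(F3)] The field $\phi$ satisfies the FKG inequality, since its covariance is non-negative \cite{Pitt}.
\item[(F4)] (Strong Markov property \cite{Lupu}.) Let $K$ be the closure of the union of a finite set $A$ with all clusters, or all negative clusters, that meet $A$. Given $K$ and $\phi|_K$, the field outside $K$ is the harmonic extension of $\phi|_K$ plus a GFF on $\tZ^d\setminus K$.
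\item[(F5)] (Dynkin's isomorphism \cite[Chapter 8]{MR}, combined with (F1); see \cite{W2}.) For vertices $x,y$ and measurable $H\ge0$,
\[
\E\big[|\phi_x||\phi_y|H(\phi^2);x\lr y\big]=\bE_x\int_0^\infty H(\phi^2+2\ell_t)\,d\ell_t(y).
\]
\end{enumerate}
By (F1), for $y,\zeta\in O$,
\begin{equation}\label{twopoint}
\E\big[|\phi^O_y|;y\lr\zeta\text{ for }\phi^O\big]=\E[\phi_y^O\operatorname{sgn}\phi_\zeta^O]=\sqrt{\frac2\pi}\,\frac{G^O(y,\zeta)}{\sqrt{G^O(\zeta,\zeta)}}.
\end{equation}
If $K$ is the range of a path started at a vertex, let $K^\bullet$ consist of the vertices and the topological boundary points of $K$. It has a bounded number of points on each edge. A cluster containing a vertex meets $K$ if and only if it meets $K^\bullet$. Thus, for a vertex $y$,
\begin{equation}\label{union}
\E[|\phi_y|;y\lr K]\le C\sum_{w\in K\cap\Z^d}G(y,w).
\end{equation}

Let $\widehat\psi_t$ equal $\sqrt{\phi^2+2\ell_t}$ on the component of $X_0$ in $\{\phi^2+2\ell_t>0\}$, and $0$ elsewhere. The support of $\widehat\psi_\infty$ is a weighted version of the incipient infinite cluster \cite{W2}. Note that
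\begin{equation}\label{hat}
\widehat\psi_t(y)\le|\phi_y|\one_{y\lr\cR_t}+\sqrt{2\ell_t(y)},\qquad E_x\sqrt{2\ell_\infty(y)}\le CG(x,y).
\end{equation}
We define
\[
\rho(y):=\bE_0[|\phi_y|;y\lr\cR_\infty],\qquad V(r):=\sum_{|y|<r}G(0,y)\rho(y).
\]
By \eqref{union}, $\rho\le CG_2$. In particular $V(2r)-V(r)\le C$, and $V$ is bounded when $d>6$.

\subsection{The Brownian snake}
Under $\mathbb N_\xi$, the range $\cZ$ is a compact set containing $\xi$. By \cite[Chapter VI]{LG}, for every bounded open set $\Omega$,
\begin{equation}\label{snake}
W_\Omega(\xi)=4\,\mathbb N_\xi(\cZ\not\subset\Omega)\in(0,\infty),\qquad\xi\in\Omega.
\end{equation}
Scaling gives $W_{s\Omega}(0)=s^{-2}W_\Omega(0)$.

\section{Main tools}\label{sec:tools}

For a finite set $A\subset\tZ^d$, let $\cC^+$ and $\cC^-$ be the unions of the positive and of the negative clusters meeting $A$. Put
\[
\cC:=\cC^+\cup\cC^-,\qquad\psi^\pm:=|\phi|\one_{\cC^\pm},\qquad\psi:=\psi^++\psi^-,\qquad u:=\E\psi=2\E\psi^\pm.
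\]
Except in Lemma \ref{conc}, $A$ is a set of vertices. For $x\in D\subset\Z^d$, let
\[
p_D(x):=\bP_x(\cR_{\tau_D}\cap\cC^-\ne\emptyset).
\]

\subsection{Concentration}

\begin{lemma}\label{conc}
Let $f\ge0$ be finitely supported on $\Z^d$. The variances of $\langle\psi^+,f\rangle$ and $\langle\psi,f\rangle$ are at most $\|f\|_G^2$. For each $m\ge1$,
\[
\|\langle\psi,f\rangle\|_{L^m}\le C(m)\big(\langle u,f\rangle+\|f\|_G\big).
\]
\end{lemma}

\begin{proof}
The variables $a^\pm:=\langle\psi^\pm,f\rangle$ have the same law. Since $a^+$ is increasing in $\phi$ and $a^-$ is decreasing, their covariance is non-positive by (F3). By (F1), $a^+-a^-$ is the conditional expectation of $\langle\phi,f\rangle$ given $|\phi|$ and the signs on $\cC$. Hence $\|a^+-a^-\|_{L^m}\le\|\langle\phi,f\rangle\|_{L^m}$, and $m=2$ gives the variance bounds.

The event $\{a^-\le2\E a^-\}$ is increasing and has probability at least $\frac12$. By (F3) again,
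\[
\tfrac12\E(a^+-2\E a^+)_+^m\le\E\big[(a^+-2\E a^+)_+^m;a^-\le2\E a^-\big]\le\E|a^+-a^-|^m.
\]
This proves the moment bound.
\end{proof}

\begin{corollary}\label{decouple}
Let $D=D(x,r)$ with $r\ge 1$, and let $\eta\in(0,1)$. Let $\sigma\le\tau_{D(x,(1-\eta)r)}$ be a stopping time of $X$ with $X_\sigma\in\Z^d$. If $Y$ is a function of $\phi$ and $(X_t)_{t\le\sigma}$, then
\[
\big|\bE_x[\psi(X_{\tau_D})Y]-\bE_x[\cH_Du(X_\sigma)Y]\big|\le C(\eta)r^{1-d/2}\|Y\|_{L^2}.
\]
The same holds with $2\psi^+$ in place of $\psi$.
\end{corollary}

\begin{proof}
Condition on the path up to $\sigma$, and let $f$ be the exit distribution of $D$ from $X_\sigma$. We may replace $\psi(X_{\tau_D})$ by $\langle\psi,f\rangle$. For $y\notin D$ we have $Gf(y)=G(X_\sigma,y)$, so $\|f\|_G^2\le C(\eta)r^{2-d}$. Now apply Lemma \ref{conc} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The defect in the mean value property}

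\begin{lemma}\label{defect}
If $D$ is finite and disjoint from $A$, and $x\in D$, then
\begin{equation}\label{defup}
0\le\cH_Du(x)-u(x)\le p_D(x)\max_{\overline D}u.
\end{equation}
If moreover $D=D(x,r)$ and $D'=D(x,(1-\eta)r)$, then
\begin{equation}\label{deflow}
\cH_Du(x)-u(x)\ge p_{D'}(x)\min_{\overline{D'}}\cH_Du-C(\eta)r^{1-d/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be the closure of $A\cup\cC^-$, and let $\mathcal F$ be generated by $K$ and $\phi|_K$. By (F1), the clusters missing $A$ contribute nothing to $\E[\phi\mid\mathcal F]$. Therefore
\[
h:=\E[\psi^+\mid\mathcal F]=\E[\phi\mid\mathcal F]+\psi^-.
\]
This function is continuous, vanishes on the closure of $\cC^-$, and is harmonic off $K$ by (F4). The boundary of $\cC^-$ consists of finitely many interior points of edges, so $X$ enters $\cC^-$ as soon as it hits this boundary. Optional stopping gives $h(x)=E_x[h(X_{\tau_D});\cR_{\tau_D}\cap\cC^-=\emptyset]$. Taking expectations,
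\[
\cH_Du(x)-u(x)=\bE_x\big[2\psi^+(X_{\tau_D});\cR_{\tau_D}\cap\cC^-\ne\emptyset\big].
\]
For a fixed path, the event on the right is decreasing in $\phi$, so (F3) gives \eqref{defup}. For \eqref{deflow}, replace this event by $\{\cR_{\tau_{D'}}\cap\cC^-\ne\emptyset\}$ and use Corollary \ref{decouple}.
\end{proof}

\subsection{Inserting a path}
For a continuous function $\mathsf f\ge0$ on $\tZ^d$, let $M_z(\mathsf f)$ be the sum of $\sqrt{\mathsf f(a)}$ over those $a\in A$ that lie in the component of $z$ in $\{\mathsf f>0\}$. Then $\psi(z)=\sum_{a\in A:\,a\lr z}|\phi_z||\phi_a|/M_z(\phi^2)$. By (F5), for measurable $H\ge0$,
\begin{equation}\label{insert}
\E[\psi(z)H(\phi^2)]=\sum_{a\in A}\bE_z\int_0^\infty\frac{H(\phi^2+2\ell_t)}{M_z(\phi^2+2\ell_t)}\,d\ell_t(a).
\end{equation}

\begin{lemma}\label{dom}
If $D\ni z$ is finite and disjoint from $A$, and $\tau=\tau_D$, then for every measurable $H\ge0$,
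\[
\E[\psi(z)H(\phi^2)]\le\bE_z\big[\psi(X_\tau)H(\phi^2+2\ell_\tau)\big].
\]
\end{lemma}

\begin{proof}
Only times $t>\tau$ contribute to \eqref{insert}. For such $t$, the points $z$ and $X_\tau$ are connected in $\{\ell_t>0\}$, so
\[
M_z(\phi^2+2\ell_t)\ge M_{X_\tau}\big(\phi^2+2(\ell_t-\ell_\tau)\big).
\]
Use this in the denominator and condition on the path up to $\tau$. By the Markov property, what remains is the right side of \eqref{insert} for the starting point $X_\tau$ and the functional $H(\cdot+2\ell_\tau)$.
\end{proof}

We also record that, by (F4) and (F2), for every increasing $F\ge0$,
\begin{equation}\label{BK}
\E\big[\psi(w)F(|\phi|\one_{\cC^c})\big]\le u(w)\,\E F(|\phi|).
\end{equation}

\begin{corollary}\label{cor:dom}
Let $r\ge1$ and $D(z,3r)\cap A=\emptyset$. Suppose that $u\le\bar u$ on $D(z,3r)$.

(1) If $H\ge0$ is decreasing and $\sigma\le\tau_{D(z,r/2)}$ is a stopping time with $X_\sigma\in\Z^d$, then
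\[
\E[\psi(z)H(\phi^2)]\le(\bar u+Cr^{1-d/2})\,\|H(\phi^2+2\ell_\sigma)\|_{L^2(\bP_z)}.
\]

(2) If $f\ge0$ is supported in $D(z,3r)$, then
\[
\E[\psi(z)\langle\psi,f\rangle]\le\bar u\sum_yf(y)\big(\rho(y-z)+CG(z,y)+\bar u\big)+Cr^{1-d/2}\|f\|_G.
\]

(3) The potential $U_r(z):=\sum_{y\in D(z,2r)}G(z,y)\psi(y)$ satisfies
\[
\E[\psi(z)U_r(z)]\le\bar u\big(V(2r)+C+Cr^2\bar u\big)+C\Lambda(r)r^{1-d/2}.
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{dom} with $D=D(z,r)$. Item (1) follows from $\ell_\tau\ge\ell_\sigma$ and Corollary \ref{decouple}.

For (2), the value of $\psi(y)$ computed from $\phi^2+2\ell_\tau$ is at most
\[
|\phi_y|\one_{y\notin\cC,\,y\lr\cR_\tau}+\sqrt{2\ell_\tau(y)}+\psi(y).
\]
We handle the first term by \eqref{BK}, for a fixed path, and the second by \eqref{hat}. The third contributes $\E[\cH_D\psi(z)\langle\psi,f\rangle]$, which by Lemma \ref{conc} is at most $\bar u^2\sum_yf(y)+Cr^{1-d/2}\|f\|_G$.

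Item (3) is the case $f=G(z,\cdot)\one_{D(z,2r)}$, for which $\|f\|_G^2\le\sum_{|y|<2r}G(0,y)G_2(y)\le C\Lambda(r)^2$.
\end{proof}

Item (1) will be used with functionals containing the factor $|\phi_z|^{-1}$. Since $\ell_{\sigma_1}(z)$ is exponential under $\bP_z$, the variable
\begin{equation}\label{Z}
Z:=(\phi_z^2+2\ell_{\sigma_1}(z))^{-1/2}\quad\text{satisfies}\quad\bP_z(Z>s)\le Cs^{-3}.
\end{equation}

\subsection{Hitting probabilities and potentials}

\begin{lemma}\label{pot}
Let $\mathcal S$ be a finite union of clusters, each containing a vertex, and let $\chi=|\phi|\one_{\mathcal S}$. For $x\in D\subset D^+\subset\Z^d$ and $\lambda>0$,
\begin{align}
P_x(\cR_{\tau_D}\cap\mathcal S\ne\emptyset)&\ge\frac1\lambda\sum_zG_D(x,z)\chi(z)\one_{G_D\chi(z)\le\lambda},\label{potlow}\\
P_x(\cR_{\tau_D}\cap\mathcal S\ne\emptyset)&\le\frac{G_{D^+}\chi(x)}\lambda+C\sum_{z\in\mathcal S\cap\overline D}G(x,z)\one\Big\{\min_{|z'-z|\le1}G_{D^+}\chi(z')<\lambda\Big\},\label{potup}
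\end{align}
where the minimum is over vertices.
\end{lemma}

\begin{proof}
Let $\chi'=\chi\one_{G_D\chi\le\lambda}$ on $\Z^d$. On the support of $\chi'$ we have $G_D\chi'\le\lambda$, so the Markov property at the first visit to this support gives \eqref{potlow}.

If $\cR_{\tau_D}$ meets $\mathcal S$, then before leaving $D$ the walk visits a vertex $z'$ within distance $1$ of a vertex $z\in\mathcal S\cap\overline D$. The function $G_{D^+}\chi$ is non-negative and superharmonic in $D^+$. Hence the walk reaches $\{G_{D^+}\chi\ge\lambda\}$ before leaving $D$ with probability at most $G_{D^+}\chi(x)/\lambda$. A union bound over the other choices of $z'$ gives \eqref{potup}.
\end{proof}

\section{Bounds up to constants}

The logarithm in dimension six comes from the following proposition. It is proved in Section \ref{sec:six}, using only the results of the preceding sections.

\begin{proposition}\label{prop6}
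For $d=6$, as $|y|\to\infty$ and $r\to\infty$,
\[
\rho(y)\sim\frac{G_2(y)}{V(|y|)},\qquad V(r)^2\sim\frac{\log r}{32\pi^3}.
\]
\end{proposition}

Consequently, for all $d\ge6$,
\begin{equation}\label{rhoV}
\rho(y)\le CG_2(y)/\Lambda(|y|),\qquad V(r)\le C\Lambda(r).
\end{equation}

\begin{lemma}\label{growth}
There are $c_1\in(0,1)$ and $r_0<\infty$ with the following property. If $r\ge r_0$, $D(x,4r)\cap A=\emptyset$ and $u(x)\ge\omega(r)$, then $\max_{D(x,4r)}u\ge(1+c_1)u(x)$.
\end{lemma}

\begin{proof}
We may assume that $u\le2u(x)$ on $D(x,4r)$. Let $D'=D(x,r)$, and let $T$ be the number of steps needed to leave $D'$. By \eqref{defup}, $u$ is subharmonic off $A$. For $j\le cr^2$ this gives
\[
E_x[u(S_j);j<T]\ge u(x)-2u(x)P_x(T\le j)\ge\tfrac12u(x).
\]
Hence $G_{D'}u(x)\ge cr^2u(x)$. For $z\in D'$ we have $G_{D'}\psi(z)\le U_r(z)$. Also $\E[\psi(z)U_r(z)]\le Cr^2u(x)^2$, by Corollary \ref{cor:dom}(3), \eqref{rhoV} and $u(x)\ge\omega(r)$. Applying \eqref{potlow} to $\cC$, with sign symmetry and Markov's inequality, we get
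\[
2p_{D'}(x)\ge c\lambda^{-1}r^2u(x)-C\lambda^{-2}r^4u(x)^2.
\]
Taking $\lambda$ to be a large multiple of $r^2u(x)$ yields $p_{D'}(x)\ge c$.

Let $D=D(x,2r)$. By Harnack's inequality, $\cH_Du\ge cu(x)$ on $\overline{D'}$. Thus \eqref{deflow} gives $\cH_Du(x)-u(x)\ge cu(x)-Cr^{1-d/2}$, which is at least $c_1u(x)$ for large $r$.
\end{proof}

Given a bounded open set $\Omega$, let $\Omega_N:=N\Omega\cap\Z^d$. Except in Section \ref{sec:six}, we take from now on $A=\overline{\Omega_N}\setminus\Omega_N$. For $x\in\Omega_N$, let $\delta(x)$ be its distance to $\Z^d\setminus\Omega_N$.

\begin{lemma}\label{apriori}
For $x\in\Omega_N$ we have $u(x)\le C\omega(\delta(x))$. If $r\ge1$, $D(y,r)\cap\Omega_N=\emptyset$ and $|x-y|\le Jr$, then $u(x)\ge c(J)\omega(r)$.
\end{lemma}

\begin{proof}
Choose $\eps\in(0,\frac18)$ such that $\omega(s')<(1+c_1)\omega(s)$ whenever $|s'-s|\le4\eps s$. Let $x$ maximize $u(x)/\omega(\delta(x))$ on $\Omega_N$, and put $r=\eps\delta(x)$. Then $u<(1+c_1)u(x)$ on $D(x,4r)$. By Lemma \ref{growth}, either $r<r_0$ or $u(x)<\omega(r)$. Since $u\le\E|\phi_0|$, the maximum is at most $C$ in both cases.

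For the lower bound, replacing $A$ by $D(y,r)$ can only decrease $u(x)$. After this replacement, \eqref{insert} with $H=1$ gives
\[
u(x)\ge\bE_x\bigg[\frac{\sum_{a\in D(y,r)}\ell_\infty(a)}{\sum_{a\in D(y,r)}\widehat\psi_\infty(a)}\bigg],
\]
where $0/0=0$. The numerator exceeds $cr^2$ with probability at least $c(J)$. By \eqref{hat} and \eqref{rhoV}, the denominator has mean at most $C(J)r^4/\Lambda(r)$. Markov's inequality finishes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

Define $v_N(\xi):=u(\lfloor N\xi\rfloor)/\omega(N)$ for $\xi\in\Omega$. By Lemma \ref{apriori}, on each compact subset of $\Omega$ these functions are bounded above and away from $0$, uniformly for large $N$. The core of the proof is the next proposition, which is established in Sections \ref{sec:high} and \ref{sec:hitsix}.

\begin{proposition}\label{hit}
There is $\kappa\in[0,\infty)$, depending only on $d$ and equal to $\sqrt{32\pi^3}$ when $d=6$, such that the following holds. Let $x_N$ be vertices with $x_N/N\to\xi\in\Omega$, and let $p_N(\eps):=p_{D(x_N,\eps N)}(x_N)$.

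(1) For all small $\eps>0$, $\limsup_Np_N(\eps)\le C(\Omega,\xi)\eps^2$.

(2) If, along a subsequence, $v_N$ converges locally uniformly to a continuous function $v$, then along that subsequence
\[
\lim_{\eps\to0}\limsup_N\Big|\eps^{-2}p_N(\eps)-\frac\kappa{4d}v(\xi)\Big|=0.
\]
\end{proposition}

\subsection{The limiting equation}

\begin{lemma}\label{pde}
Every subsequence of $(v_N)$ has a further subsequence converging locally uniformly to a continuous function $v$. Every such limit is a smooth solution of $\Delta v=\frac\kappa2v^2$ in $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $x_N/N$ and $y_N/N$ both tend to $\xi\in\Omega$, and let $D=D(x_N,\eps N)$. For large $N$ we have $D\subset D(y_N,2\eps N)$. By \eqref{defup} and Proposition \ref{hit}(1), $u$ differs from $\cH_Du$ at both points by at most $C(\Omega,\xi)\eps^2\omega(N)$. By the gradient estimate, $\cH_Du(x_N)-\cH_Du(y_N)=o(\omega(N))$. Since $\eps$ is arbitrary, $u(x_N)-u(y_N)=o(\omega(N))$. Thus $(v_N)$ is asymptotically equicontinuous on compact sets, and the Arzel\`a--Ascoli argument gives the first claim.

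Let $m_\eps v(\xi)$ be the average of $v$ on the sphere of center $\xi$ and radius $\eps$. By the invariance principle, $\cH_Du(x_N)/\omega(N)\to m_\eps v(\xi)$. Divide \eqref{defup} and \eqref{deflow} by $\eps^2\omega(N)$, and let $N\to\infty$, $\eps\to0$ and $\eta\to0$ in this order. Proposition \ref{hit}(2) gives
\[
\lim_{\eps\to0}\frac{2d}{\eps^2}\big(m_\eps v(\xi)-v(\xi)\big)=\frac\kappa2v(\xi)^2,\qquad\xi\in\Omega.
\]
On a small ball, subtract from $v$ a Newtonian potential whose Laplacian is $\frac\kappa2v^2$. For the difference the above limit vanishes at every point, so the difference is harmonic by Blaschke's theorem. Elliptic regularity completes the proof.
\end{proof}

\subsection{The local limit}
For a compact set $K\subset\tZ^d$, let $K'$ be the set of vertices at distance less than $1$ from $K$. Define
\[
F_K(\chi):=\frac{\one\{\chi\not\equiv0\text{ on }K\}}{\sum_{y\in K'}\chi(y)},\qquad q(K):=\sum_{z\in K'}\bE_zF_K(\widehat\psi_\infty),
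\]
with $F_K=0$ when the denominator vanishes. Under $\bP_0$, the variable $\widehat\psi_\infty(0)^2/g$ is chi-squared with three degrees of freedom. Hence $q(K)<\infty$ and $q(\{0\})=\sqrt{2/(\pi g)}$. The next lemma does not rely on Proposition \ref{hit}.

\begin{lemma}\label{local}
Suppose that $v_N\to v$ locally uniformly along a subsequence, with $v$ continuous, and that $z_N/N\to\xi\in\Omega$. Then along that subsequence, for every compact $K\subset\tZ^d$,
\[
\PP(z_N+K\lr A)/\omega(N)\to q(K)v(\xi).
\]
\end{lemma}

\begin{proof}
Write $z=z_N$. We first show that for every compact $K$ and every measurable $F$ with values in $[0,1]$ that depends only on the restriction of its argument to $K$,
\begin{equation}\label{localF}
\E\big[\psi(z)F(\psi(z+\cdot))\big]/\omega(N)\to v(\xi)\,\bE_0F(\widehat\psi_\infty).
\end{equation}
The upper bound suffices, since it can also be applied to $1-F$.

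Use Lemma \ref{dom} with $D=D(z,\eps N)$, and set $\bar u=\max_{\overline D}u$ and $\sigma=\tau_{D(z,k)}$ for a fixed $k$. Let $\mathsf B$ be the event that after time $\sigma$ the path meets $z+K$ or a cluster meeting $z+K$. Its probability $\beta_k$ does not depend on $N$. By transience and (F1), $\beta_k\to0$ as $k\to\infty$.

Suppose that $X_\tau\in\cC$, and that neither $\mathsf B$ nor $\{z+K\lr A\}$ occurs. Then the function $\psi$ computed from $\phi^2+2\ell_\tau$ agrees with $\widehat\psi_\sigma$ on $z+K$. The expectation in \eqref{localF} is therefore at most
\[
\bE_z\Big[\psi(X_\tau)\Big(F(\widehat\psi_\sigma(z+\cdot))+\one_{z+K\lr A}+\one_{\mathsf B\setminus\{z+K\lr A\}}\Big)\Big].
\]
Apply Corollary \ref{decouple} to the first two terms and \eqref{BK} to the third. Off $\mathsf B$ we have $\widehat\psi_\sigma=\widehat\psi_\infty$ on $z+K$, so the result is at most
\[
\bar u\big(\bE_0F(\widehat\psi_\infty)+2\beta_k+\PP(z+K\lr A)\big)+C(\eps N)^{1-d/2}.
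\]
The FKG inequality for $|\phi|$ gives
\begin{equation}\label{unweight}
\PP(y\in\cC)\le Cu(y),\qquad\PP(y,y'\in\cC)\le C\E[\psi(y)\psi(y')].
\end{equation}
In particular $\PP(z+K\lr A)\to0$. Letting $N\to\infty$, $k\to\infty$ and $\eps\to0$ proves \eqref{localF}.

Now $\one_{z+K\lr A}=\sum_{y\in K'}\psi(z+y)F_K(\psi(z+\cdot))$. For $b<\infty$, \eqref{localF} applies to each term with $F_K\wedge b$ in place of $F_K$. For $w=z+y$, the expected truncation error is at most $\PP(w\in\cC,|\phi_w|<1/b)$. Corollary \ref{cor:dom}(1), with $H=|\phi_w|^{-1}\one_{|\phi_w|<1/b}$ and $\sigma=\sigma_1$, bounds this by $C(\Omega,\xi)\omega(N)\|Z\one_{Z>b}\|_{L^2}$. By \eqref{Z}, we conclude on letting $b\to\infty$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm1} assuming Propositions \ref{prop6} and \ref{hit}]
Call $\Omega$ \emph{cubical} if it is the interior of a finite union of closed cubes of a grid. For such $\Omega$, the lower bound in Lemma \ref{apriori} shows that every subsequential limit satisfies $v(\xi)\ge c\operatorname{dist}(\xi,\partial\Omega)^{-2}$ near $\partial\Omega$. A harmonic function cannot tend to $+\infty$ along the whole boundary, so $\kappa>0$. Set
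\begin{equation}\label{alpha}
\alpha_d:=\kappa^{-1}\sqrt{2/(\pi g)}.
\end{equation}
For $d=6$ this equals $(4\pi^2\sqrt g)^{-1}$.

Let $\Omega\ni0$ be any bounded open set. By (F1), $\theta_\Omega(N)=\frac12\PP(0\lr A)$. By Lemmas \ref{pde} and \ref{local}, every limit point of $\theta_\Omega(N)/\omega(N)$ has the form $\alpha_dW(0)$, where $W=\frac\kappa2v\ge0$ solves $\Delta W=W^2$ in $\Omega$. By maximality, $W\le W_\Omega$.

For a lower bound, let $\Omega'$ be a bounded open neighborhood of the closure $\overline\Omega$. Choose a cubical $\Omega''\supset\Omega$ whose closure lies in $\Omega'$, so that $\theta_\Omega\ge\theta_{\Omega''}$. Any limit $W$ associated with $\Omega''$ blows up on $\partial\Omega''$, whereas $W_{\Omega'}$ is bounded on $\Omega''$. At a positive maximum of $W_{\Omega'}-W$ we would have $0\ge\Delta(W_{\Omega'}-W)=W_{\Omega'}^2-W^2>0$. Hence $W\ge W_{\Omega'}$. Shrinking $\Omega'$ and using \eqref{snake}, we obtain
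\begin{equation}\label{sandwich}
\mathbb N_0(\cZ\not\subset\overline\Omega)\le\liminf_N\frac{\theta_\Omega(N)}{4\alpha_d\omega(N)}\le\limsup_N\frac{\theta_\Omega(N)}{4\alpha_d\omega(N)}\le\mathbb N_0(\cZ\not\subset\Omega).
\end{equation}
If $\Omega$ is convex, then $\overline\Omega\subset s\Omega$ for all $s>1$, and the two extreme terms agree by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Call a bounded open set containing $0$ \emph{good} if the extreme terms of \eqref{sandwich} agree for it. The intersection of two good sets is good. Let $\mu_N$ and $\mu$ be the conditional laws in the statement. For good $\Omega'$,
\[
\mu_N(\cK\subset\Omega')=\frac{\theta_{\Omega\cap\Omega'}(N)-\theta_{\Omega'}(N)}{\theta_\Omega(N)}\longrightarrow\mu(\cK\subset\Omega').
\]
For a compact set $F\ni0$, let $d_F(\cK):=\max_{\zeta\in\cK}\operatorname{dist}(\zeta,F)$, a continuous function of $\cK$. The open $s$-neighborhood of $F$ is good unless $\mathbb N_0(d_F(\cZ)=s)>0$, which happens for at most countably many $s>0$. So the law of $d_F$ under $\mu_N$ converges to its law under $\mu$.

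The case $F=\{0\}$ gives tightness. Any limit point of $(\mu_N)$ agrees with $\mu$ on the events $\{\cK\subset F\}=\{d_F=0\}$. These events form a $\pi$-system that generates the Borel $\sigma$-field on compact sets containing $0$.
\end{proof}

\section{Proof of Proposition \ref{hit} for $d>6$}\label{sec:high}

Here and in Section \ref{sec:hitsix}, fix $\eps<\frac1{12}\operatorname{dist}(\xi,\partial\Omega)$ and write
\[
x=x_N,\qquad r=\eps N,\qquad D=D(x,r),\qquad\bar u=\max_{D(x,5r)}u.
\]
By Lemma \ref{apriori}, $\bar u\le C(\Omega,\xi)\omega(N)$ for large $N$.

Let $T$ be the number of steps needed to leave $D$. Call a vertex \emph{close} if it is within distance $1$ of $\cC\cap\Z^d$. If $\cR[\sigma_l,\sigma_{l+1}]$ meets $\cC$, then $S_l$ is close. By \eqref{unweight}, $p_N(\eps)\le C\bar uE_xT$. This proves Item (1), and with it the first claim of Lemma \ref{pde}.

For an integer $t\geq 1$, let $q_t:=E_0q(\cR_{\sigma_t})$. Subsequential limits $v$ exist and are positive, so Lemma \ref{local} shows that $q(K_1\cup K_2)\le q(K_1)+q(K_2)$. As $q$ is translation invariant, $(q_t)$ is subadditive. We define
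\begin{equation}\label{kappa}
\kappa:=2d\lim_{t\to\infty}q_t/t.
\end{equation}
We now work along the subsequence in Item (2), with $t$ fixed. By Lemma \ref{local}, \eqref{unweight} and dominated convergence,
\begin{equation}\label{block}
\max_{z\in D}\big|N^2\bP_z(\cR_{\sigma_t}\cap\cC\ne\emptyset)-q_tv(z/N)\big|\to0.
\end{equation}
Cut the path into the blocks $\cR[\sigma_{it},\sigma_{(i+1)t}]$, $i\ge0$.

\textbf{Upper bound.} Fix a block $K$ starting in $D$, and let $a=\PP(K\cap\cC^-\ne\emptyset)$. By symmetry and (F3), $\PP(K\cap\cC\ne\emptyset)\ge2a-a^2$, and $a\le C(t)\bar u\to0$. The expected number of $i$ with $it<T$ is asymptotic to $r^2/t$. A union bound, the Markov property and \eqref{block} give
\begin{equation}\label{highup}
\limsup_N\eps^{-2}p_N(\eps)\le\frac{q_t}{2t}\max_{|\zeta-\xi|\le\eps}v(\zeta).
\end{equation}

\textbf{Lower bound.} Consider the blocks that start before the walk leaves $D(x,r-t)$. They lie in $\cR_{\tau_D}$, and their expected number is again asymptotic to $r^2/t$. Let $I$ count those that meet $\cC$. Then
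\[
2p_N(\eps)\ge\bP_x(I\ge1)\ge\bE_xI-\bE_x\tbinom I2,
\]
and $\bE_xI$ is controlled by \eqref{block}.

For $l\ge0$, let $k(l)\in\{1,\dots,t\}$ be such that $t$ divides $l+k(l)$. Then $\binom I2$ is at most the number of pairs $(l,l')$ such that $l<T$, $l'\ge l+k(l)$, and $S_l,S_{l'}$ are close vertices of $D$. Put
\[
f_{k,z}(y):=(k+|y-z|^2)^{1-d/2}\one_{y\in\overline D}.
\]
For $y\in\overline D$ we have $\sum_{j\ge k}P_z(S_j=y)\le Cf_{k,z}(y)$. Since $d\ge7$,
\[
\sum_yf_{k,z}(y)G_2(y-z)\le Ck^{-1/2},\qquad\sum_yf_{k,z}(y)\le Cr^2,\qquad\|f_{k,z}\|_G\le C.
\]
By the Markov property, \eqref{unweight} and Corollary \ref{cor:dom}(2),
\[
\bE_x\tbinom I2\le\frac{Cr^2}t\sum_{k=1}^t\max_{z\in\overline D}\E[\psi(z)\langle\psi,f_{k,z}\rangle]\le Cr^2\bar u\,(t^{-1/2}+r^2\bar u)+Cr^{3-d/2}.
\]
It follows that
\[
\liminf_N\eps^{-2}p_N(\eps)\ge\frac{q_t}{2t}\min_{|\zeta-\xi|\le\eps}v(\zeta)-C(\Omega,\xi)(t^{-1/2}+\eps^2).
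\]
Letting $t\to\infty$ and then $\eps\to0$, here and in \eqref{highup}, proves Item (2). \qed

\section{The potential of a cluster in dimension six}\label{sec:six}

In this section $d=6$, and we prove Proposition \ref{prop6}. The idea is that near the scale $|y|$, the potential of the cluster of $y$ is close to $V(|y|)$ at most of its vertices. Lemma \ref{pot} then determines the probability of hitting this cluster.

\subsection{The first moment}
Fix a vertex $y$ with $|y|$ large. Let $\chi$ equal $|\phi|$ on the cluster of $y$ and $0$ elsewhere. For a vertex $z$, let $Q_z$ be the probability measure with density $|\phi_z||\phi_y|\one_{z\lr y}/G(z,y)$ with respect to $\PP$. Apply Lemma \ref{pot} to the cluster of $y$, with $x=0$ and $D=D^+=\Z^6$. Multiplying by $|\phi_y|$ and taking expectations gives
\begin{align}
\rho(y)&\ge\frac1\lambda\sum_zG(0,z)G(z,y)\,Q_z\big(G\chi(z)\le\lambda\big),\label{rholow}\\
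\rho(y)&\le\frac{G_2(y)}\lambda+C\sum_zG(0,z)G(z,y)\,Q_z\Big(\min_{|z'-z|\le1}G\chi(z')<\lambda\Big)^{1/2}.\label{rhoup}
\end{align}
In \eqref{rhoup} we used the Cauchy--Schwarz inequality and $Q_z[\phi_z^{-2}]=1/g$. The latter holds because, by (F1), $\phi_z^2/g$ is chi-squared with three degrees of freedom under $Q_z$.

Let
\[
\Gamma:=\big\{z:|y|/\log|y|\le|z-y|\le|y|\log|y|\big\},\qquad r_y:=|y|/\log^2|y|.
\]
By \eqref{green6},
\begin{equation}\label{offGamma}
\sum_{z\notin\Gamma}G(0,z)G(z,y)\le CG_2(y)/\log^2|y|.
\end{equation}
By (F5), the law of $\phi^2$ under $Q_z$ is obtained by adding to an unconditioned $\phi^2$ twice the local time of an independent path $\gamma$ from $z$ to $y$. This path is the Doob transform of $X$ by $G(\cdot,y)$. Let $\gamma^1$ be its part up to the exit from $D(z,r_y)$, and $\gamma^2$ the rest. Uniformly in $z\in\Gamma$, the law of $\gamma^1$ has density
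\begin{equation}\label{density}
G(X_{\tau_{D(z,r_y)}},y)/G(z,y)=1+o(1)
\end{equation}
with respect to the law of the stopped Brownian motion.

\begin{lemma}\label{mean}
Uniformly in $z\in\Gamma$,
\[
Q_z[G\chi(z)]\le(1+o(1))V(|y|)+C\log\log|y|.
\]
Moreover, $V(r)\ge c\sqrt{\log r}$ for all large $r$.
\end{lemma}

\begin{proof}
As in \eqref{hat}, bound $\chi(w)$ by $|\phi_w|\one_{w\lr\gamma^1}+|\phi_w|\one_{w\lr\gamma^2}$ plus the square root of twice the local time of $\gamma$ at $w$. We estimate the contribution of each term to $Q_z[G\chi(z)]$.

By \eqref{density} and \eqref{union}, the first term contributes at most
\[
(1+o(1))V(2r_y)+Cr_y^2\sum_{|w-z|\ge2r_y}G(z,w)^2\le(1+o(1))V(|y|)+C.
\]
Given its starting point $z'$, the path $\gamma^2$ visits $w$ with probability at most $CG(z',w)G(w,y)/G(z',y)$. By \eqref{union}, the second term contributes at most
\[
C\max_{z'}\sum_wG_2(w-z)\frac{G(z',w)G(w,y)}{G(z',y)},
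\]
where $r_y\le|z'-z|\le r_y+1$. Put $s=|z-y|$. Each of the regions $\{|w-z|\le2r_y\}$, $\{|w-y|\le s/2\}$ and $\{|w-z|\ge2s\}$ contributes $O(1)$ to the sum. Elsewhere the summand is at most $C|w-z|^{-6}$. The total is at most $C\log(s/r_y)\le C\log\log|y|$. Finally, the third term contributes at most $C\sum_wG(z,w)^2G(w,y)/G(z,y)\le C$. This proves the first claim.

Markov's inequality, \eqref{rholow} and \eqref{offGamma} now give $\rho(y)\ge cG_2(y)/(V(|y|)+\log\log|y|)$ for large $|y|$. Multiply by $G(0,y)$ and sum over $|y|<r$. Since $V$ is increasing, we get $V(r)(V(r)+\log\log r)\ge c\log r$, which gives the second claim.
\end{proof}

\subsection{The lower tail}
Under $\bP_0$, define
\[
U^*(r):=\min_{e\in\Z^6,\,|e|\le1}\ \sum_{|w|<r}G(e,w)|\phi_w|\one\{w\lr\cR_{\tau_{D(0,r)}}\}.
\]

\begin{lemma}\label{tail}
For every $\eta\in(0,1)$ and all large $r$,
\[
\bP_0\big(U^*(r)<(1-\eta)V(r)\big)\le\exp(-\log^{1/3}r).
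\]
\end{lemma}

\begin{proof}
Let $n=\lfloor\log_2r\rfloor$, $L=\lceil\log_2n\rceil$ and $\tau_j=\tau_{D(0,2^j)}$. For $L+2\le k\le n-L$, put
\begin{gather*}
f_k(w):=G(0,w)\one_{2^k\le|w|<2^{k+1}},\qquad s_k:=\langle\rho,f_k\rangle,\\
K_k:=\cR[\tau_{k-L-2},\tau_{k+L}],\qquad O_k:=\{\zeta\in\tZ^6:2^{k-L}<|\zeta|<2^{k+L}\},\\
Y_k:=\sum_wf_k(w)|\phi^{O_k}_w|\one\{w\lr K_k\text{ for }\phi^{O_k}\},
\end{gather*}
using the coupling in (F2). Then
\begin{equation}\label{sumY}
U^*(r)\ge(1-o(1))\sum_kY_k,\qquad\sum_ks_k\ge V(r)-CL.
\end{equation}
Let $L'=2L+2$. Let $\mathcal F_k$ be generated by the path up to $\tau_{k-L-2}$ and the fields $|\phi^{O_j}|$ with $j\le k-L'$. Then $Y_j$ is $\mathcal F_k$-measurable for $j\le k-L'$. The conditional law of $Y_k$ given $\mathcal F_k$ depends only on $z:=X_{\tau_{k-L-2}}$, and $|z|\le2^{k-L-1}$.

\textbf{Step 1: the conditional mean.} We claim that $\bE_0[Y_k\mid\mathcal F_k]\ge s_k-C/n$. If we used the full field and the entire path from $z$, the mean would be $\sum_wf_k(w)\rho(w-z)$. This differs from $s_k$ by at most
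\[
C\sum_w|f_k(w+z)-f_k(w)|G_2(w)\le C2^{-L}.
\]
Since $\sum_wf_k(w)\le C2^{2k}$ and $\rho\le CG_2$, stopping the path at $\tau_{k+L}$ costs at most $C2^{-2L}$.

It remains to replace $\phi$ by $\phi^{O_k}$. Fix the path and a vertex $w$ in the support of $f_k$. We use $\max_ia_i-\max_ib_i\le\sum_i(a_i-b_i)$, valid when $a_i\ge b_i$, together with \eqref{twopoint} and $G^{O_k}\le G$. The replacement decreases $\E[|\phi_w|;w\lr K_k]$ by at most
\[
C\sum_{\zeta\in K_k^\bullet}(G-G^{O_k})(w,\zeta)=C\,E\sum_{\zeta\in K_k^\bullet}G(\Xi,\zeta),
\]
where $\Xi$ is the exit point from $O_k$ of an independent Brownian motion started at $w$. Averaged over $K_k$, this is at most $CE|\Xi-z|^{-2}$. The point $\Xi$ is on the inner boundary with probability at most $C2^{-4L}$, so
\[
E|\Xi-z|^{-2}\le C2^{-4L}2^{-2(k-L)}+C2^{-2(k+L)}\le C2^{-2k-2L}.
\]
Summing against $f_k$ gives a cost of at most $C2^{-2L}$, and the claim follows.

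\textbf{Step 2: the conditional moments.} We have $\|f_k\|_G\le C$. Apply Lemma \ref{conc} with $A=K_k^\bullet$, and use \eqref{union}. Given the path, the $L^m$ norm of $Y_k$ is then at most $C(m)(1+\sum_jGf_k(S_j))$, where $S$ is the walk from $z$. For every starting vertex $x$,
\[
E_x\sum_jGf_k(S_j)=2d\sum_wG_2(w-x)f_k(w)\le C.
\]
By the Markov property, the $m$-th moment of this sum is at most $m!\,C^m$. Thus $\bE_0[Y_k^{11}\mid\mathcal F_k]\le C$. With $b=n^{1/10}$, Step 1 yields
\[
\bE_0[Y_k\wedge b\mid\mathcal F_k]\ge s_k-C/n.
\]

\textbf{Step 3: an exponential bound.} Let $\lambda=\eta/(4b)$. For $t\ge0$ we have $e^{-\lambda t}\le1-\lambda(1-\frac\eta4)(t\wedge b)$. Hence
\[
\bE_0[e^{-\lambda Y_k}\mid\mathcal F_k]\le\exp\big(-\lambda(1-\tfrac\eta4)(s_k-C/n)\big).
\]
Iterate this within each residue class modulo $L'$, and apply H\"older's inequality across the classes. By \eqref{sumY},
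\[
\bE_0\exp\Big(-\frac\lambda{L'}\sum_kY_k\Big)\le\exp\Big(-\frac\lambda{L'}(1-\tfrac\eta4)(V(r)-CL)\Big).
\]
Since $V(r)\ge c\sqrt n$ by Lemma \ref{mean}, Markov's inequality gives, for large $r$,
\[
\bP_0\Big(\sum_kY_k\le(1-\tfrac\eta2)V(r)\Big)\le\exp(-c\eta^2n^{2/5}/L).
\]
Together with \eqref{sumY}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop6}]
Write $V=V(|y|)$. Since $V-V(r_y)\le C\log\log|y|$, Lemma \ref{mean} shows that $V(r_y)\sim V$. By \eqref{density} and Lemma \ref{tail}, applied to $\gamma^1$,
\begin{equation}\label{Qtail}
Q_z\Big(\min_{|z'-z|\le1}G\chi(z')<(1-\eta)V\Big)\le2\exp(-\log^{1/3}r_y)
\end{equation}
for large $|y|$ and all $z\in\Gamma$. Insert this and \eqref{offGamma} into \eqref{rhoup} with $\lambda=(1-\eta)V$. As $V\le C\log|y|$, we get $\rho(y)\le(1+o(1))G_2(y)/((1-\eta)V)$.

For any $U\ge0$ we have the elementary inequality
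\begin{equation}\label{elem}
\sqrt\eta\,V\one_{U>(1+\sqrt\eta)V}\le U-(1-\eta)V+V\one_{U<(1-\eta)V}.
\end{equation}
With Lemma \ref{mean} and \eqref{Qtail}, it gives $Q_z(G\chi(z)>(1+\sqrt\eta)V)\le\sqrt\eta+o(1)$, uniformly in $z\in\Gamma$. Use this in \eqref{rholow} with $\lambda=(1+\sqrt\eta)V$. Since $\eta$ is arbitrary, the two bounds show that $\rho(y)\sim G_2(y)/V(|y|)$.

The unit sphere of $\mathbb R^6$ has area $\pi^3$, and $V(2r)\sim V(r)$. Hence, by \eqref{green6},
\[
V(2r)^2-V(r)^2\sim2\sum_{r\le|y|<2r}G(0,y)G_2(y)\longrightarrow\frac{\log2}{32\pi^3}.
\]
Summing over dyadic scales completes the proof.
\end{proof}

\section{Proof of Proposition \ref{hit} for $d=6$}\label{sec:hitsix}

We keep the notation $x,r,D,\bar u$ of Section \ref{sec:high}. Let $V=V(N)$ and $\kappa=\sqrt{32\pi^3}$, so that $N^2\omega(N)/V\to\kappa$ by Proposition \ref{prop6}. Put
\[
\bar v:=\limsup_N\frac{\bar u}{\omega(N)},\qquad\underline v:=\liminf_N\frac{\min_Du}{\omega(N)}.
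\]
For Item (2) these limits are taken along the given subsequence, and then both tend to $v(\xi)$ as $\eps\to0$.

Fix $\eta\in(0,\frac14)$ and let $r'=N/\log N$. Call a vertex $z$ \emph{thin} if
\[
\min_{|z'-z|\le1}\sum_{w\in D(z,r')}G(z',w)|\phi_w|\one_{w\lr z}<(1-\eta)V.
\]
This event is decreasing in $\phi^2$. Let $\sigma=\tau_{D(z,r')}$. Since $V(r')\sim V$, Lemma \ref{tail} shows that $z$ is thin for $\phi^2+2\ell_\sigma$ with $\bP_z$-probability at most $\exp(-\log^{1/3}r')$. By Corollary \ref{cor:dom}(1), \eqref{Z} and H\"older's inequality,
\begin{equation}\label{thin}
\max_{z\in\overline D}\E\big[\psi(z)(1+|\phi_z|^{-1});z\text{ is thin}\big]=o(N^{-2}).
\end{equation}

\textbf{Upper bound.} Let $D^+=D(x,(1+\eta)r)$. For $z\in\overline D$, $|z'-z|\le1$ and $w\in D(z,r')$ we have $G_{D^+}(z',w)=(1-o(1))G(z',w)$, uniformly. So if $z\in\cC^-\cap\overline D$ is not thin and $N$ is large, then $G_{D^+}\psi^-(z')\ge(1-2\eta)V$ for all such $z'$. Apply \eqref{potup} to $\cC^-$ with $\lambda=(1-2\eta)V$. By \eqref{thin},
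\[
p_N(\eps)\le\frac{G_{D^+}u(x)}{2(1-2\eta)V}+o(1).
\]
Letting $N\to\infty$ and then $\eta\to0$, we obtain
\[
\limsup_N\eps^{-2}p_N(\eps)\le\frac\kappa{4d}\bar v.
\]
This proves Item (1) and the upper bound in Item (2).

\textbf{Lower bound.} Let $\lambda=(1+\sqrt\eta)V$. If $z\in\cC\cap D$ is not thin, then $U_r(z)\ge(1-\eta)V$. Take $U=U_r(z)$ in \eqref{elem}, multiply by $\psi(z)$ and take expectations. By Corollary \ref{cor:dom}(3), \eqref{thin} and $V(2r)\sim V$,
\[
\limsup_N\max_{z\in D}\frac{\E[\psi(z);U_r(z)>\lambda]}{\omega(N)}\le\beta:=\frac{\bar v(1+C\eps^2\bar v)-(1-\eta)\underline v}{\sqrt\eta}.
\]
Since $G_D\psi(z)\le U_r(z)$ on $D$, applying \eqref{potlow} to $\cC$ and using sign symmetry gives
\[
\liminf_N\eps^{-2}p_N(\eps)\ge\frac\kappa{4d}\cdot\frac{\underline v-\beta}{1+\sqrt\eta}.
\]
As $\eps\to0$ we have $\beta\to\sqrt\eta\,v(\xi)$. Letting $\eta\to0$ afterwards proves Item (2). This completes the proof of Proposition \ref{hit}, and hence of Theorems \ref{thm1} and \ref{thm2}. \qed

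\end{document}
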